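# An Integral Inequality and a Bound on the Total Scalar Curvature of Kähler Manifolds with Ricci Curvature Bounded Below

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the total scalar curvature of a closed Kähler manifold is bounded from above in terms of its dimension, its diameter and a lower bound on its Ricci curvature. No lower bound on the volume is assumed, and the manifold need not be projective. For Kähler metrics, this settles the closed case of a question of Yau and extends Petrunin's bound from sectional to Ricci curvature. We first prove an integral inequality that bounds the total scalar curvature by Tian's $\alpha$-invariant. It comes from Bochner's formula for local holomorphic coordinates, combined with a family of Monge–Ampère equations. We then bound the $\alpha$-invariant from below using only the Ricci curvature and the diameter. Three examples test the constants and the hypotheses.

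## 1. Introduction

### 1.1 Background

By the theorems of Gauss–Bonnet and Cohn-Vossen, the total curvature of a complete surface of nonnegative curvature is at most $4\pi$. Yau [24, Problem 9] asked for a version in higher dimensions. For the scalar curvature $R_g$, his question is whether $r^{2-n}\int_{B_r}R_g$ stays bounded as $r\to\infty$ on a complete $n$-manifold with $\operatorname{Ric}\geq 0$. Its form for closed manifolds is the following.

**Question.** Let $(M^n,g)$ be closed, with $\operatorname{Ric}\geq -g$ and diameter at most $D$. Is $\int_M R_g\,\mathrm{dvol}_g\leq C(n,D)$?

Petrunin [19] proved such a bound when the *sectional* curvature is bounded below. With a two-sided Ricci bound and a lower volume bound, Jiang and Naber [13] control the whole curvature tensor in $L^2$. Naber's survey [18] discusses the problem under a lower Ricci bound.

For Kähler metrics, Yang [22] studied Yau's problem under unitary symmetry. Liu and Székelyhidi [17] and Liu [16] obtained integral bounds in noncollapsed settings. Tsiamis [21] recently bounded the average scalar curvature of a Kähler manifold in terms of systoles. In the results known to us, the constant depends on a lower bound for the volume or the systole, or stronger assumptions are made on the curvature or symmetry.

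Collapse is the main difficulty. On the product of a small round sphere and a flat torus, the average scalar curvature is as large as one likes. A proof must show that the volume then shrinks at exactly the reciprocal rate.

Our integral inequality resembles Klemmensen's mass inequality [14]. On an asymptotically Euclidean Kähler manifold with nonnegative and integrable scalar curvature, and with a holomorphic coordinate $x_1+ix_2$, it reads
$$
\mathfrak m(g)\geq c\int \tfrac12|\nabla^2x_1|^2+\tfrac12|\nabla^2x_2|^2+|\nabla x_1|^2R_g .
$$
Its proof has two ideas in common with ours. The first is to apply Bochner's formula to holomorphic coordinates, which yields a curvature integral with a gradient weight. The second, which builds on Hein–LeBrun [11], is to use the Kähler condition to evaluate integrals cohomologically.

Two things are different in our setting. A closed manifold has no nonconstant holomorphic functions, so there are no global coordinates or level sets to work with. Also, the weight may be small exactly where the curvature concentrates. We use a coordinate system at every point, patched together by the heat kernel. Our analogue of the weight $|\nabla x_1|^2$ is a Hermitian form, and we prescribe a lower bound for its determinant through a Monge–Ampère equation.

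### 1.2 Structure of the Paper

Throughout, $(X^{2m},g,J)$ is a closed connected Kähler manifold of complex dimension $m$, with Kähler form $\omega$. We write $\alpha$ for Tian's $\alpha$-invariant of the class $[\omega]$, recalled in Section 2. Section 3 proves the integral inequality, which needs no pointwise curvature assumption.

**Theorem A** (Theorem 3.6). *Let $\kappa\geq0$ be such that the class $2\pi c_1(X)+\kappa[\omega]$ is nef. Then*
$$
\int_X (R_g+2m\kappa)\,\mathrm{dvol}_g\leq 2(2\pi e m)^m\,\alpha^{1-m}\Big(1+\frac{\kappa}{\alpha}\Big).
$$

The hypothesis holds whenever $\operatorname{Ric}\geq-\kappa g$. The volume does not appear on the right-hand side, because the determinant of our weight is proportional to the volume and cancels it.

The proof concentrates Monge–Ampère mass at a point, as in Demailly [6], and differentiates the pluricomplex energy [3] of the resulting measure with respect to that point. The way the Ricci tensor emerges from a family of heat kernels is related to work of Gigli and Mantegazza [10]. Our estimate of the smallest eigenvalue of the weight is an analytic counterpart of the lower bounds for Seshadri constants in [8, 1].

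Section 4 shows that the $\alpha$-invariant is controlled by the Ricci curvature and the diameter, even under collapse.

**Theorem B** (Theorem 4.2). *There are $a,C>0$, depending only on $m$ and $D$, with the following property. If $\operatorname{Ric}\geq-g$ and $\operatorname{diam}(X,g)\leq D$, then every smooth $\varphi$ with $\omega+i\partial\bar\partial\varphi>0$ and $\sup\varphi=0$ satisfies*
$$
\frac{1}{\operatorname{Vol}(X,g)}\int_X e^{-a\varphi}\,\mathrm{dvol}_g\leq C .
$$
*In particular, $\alpha\geq a$.*

Estimates such as those of Fu, Guo and Song [9] run in the other direction, from pluripotential bounds to diameter bounds. The use of a cohomological trace bound to control distances goes back to Demailly, Peternell and Schneider [7].

Together, the two theorems answer the Question for Kähler metrics in every dimension.

**Theorem C** (Theorem 4.3). *If $\operatorname{Ric}\geq-g$ and $\operatorname{diam}(X,g)\leq D$, then*
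$$
\int_X R_g\,\mathrm{dvol}_g\leq C(m,D),\qquad \int_X|\operatorname{Ric}|\,\mathrm{dvol}_g\leq C(m,D).
$$
*If $\operatorname{Ric}\geq0$, then $\int_XR_g\,\mathrm{dvol}_g\leq C(m)\operatorname{diam}(X,g)^{2m-2}$.*

We do not settle Yau's question for noncompact Kähler manifolds; Remark 3.7 explains where closedness is needed. We also make no claim about metrics that are not Kähler. Section 5 contains the examples.

## 2. Closed Kähler Manifolds

### 2.1 Potentials and the Total Scalar Curvature

We write $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ and $g=2\operatorname{Re}(g_{j\bar k}dz^j\otimes d\bar z^k)$, so that $\mathrm{dvol}_g=\omega^m/m!$. Set
$$
V=\operatorname{Vol}(X,g),\qquad d\sigma=V^{-1}\mathrm{dvol}_g,\qquad \Delta=g^{j\bar k}\partial_j\partial_{\bar k}.
$$
Thus $\Delta$ is half the Laplace–Beltrami operator. If $\rho_1,\dots,\rho_m$ are the eigenvalues of the Ricci form with respect to $\omega$, then $R_g=2\sum_j\rho_j$. Hence
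$$
\int_XR_g\,\mathrm{dvol}_g=\frac{4\pi}{(m-1)!}\,c_1(X)\cdot[\omega]^{m-1}. \tag{2.1}
$$

A *potential* is a smooth real function $\psi$ with $\omega_\psi:=\omega+i\partial\bar\partial\psi>0$. For every potential, Stokes' theorem gives
$$
\int_X\operatorname{tr}_\omega\omega_\psi\,d\sigma=m. \tag{2.2}
$$
Let $\mu_\psi=\omega_\psi^m/\int_X\omega^m$, a probability measure. Integration by parts shows that $s\mapsto\int\psi\,d\mu_{s\psi}$ is nonincreasing on $[0,1]$. In particular,
$$
I(\psi):=\int\psi\,d\sigma-\int\psi\,d\mu_\psi\geq0 .
$$
The Monge–Ampère energy $E(\psi)=\int_0^1\!\int\psi\,d\mu_{s\psi}\,ds$ satisfies $E(\psi)\leq\sup\psi$ and $E(\psi+c)=E(\psi)+c$. Its first variation is $\dot\psi\mapsto\int\dot\psi\,d\mu_\psi$; see [3].

The $\alpha$-invariant is the supremum of all $a>0$ such that $\int e^{-a(\psi-\sup\psi)}d\sigma$ is bounded independently of the potential $\psi$. It is positive and depends only on $[\omega]$ (Tian [20]).

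**Theorem 2.1** (Yau [23]; also Aubin for part (ii)). *Let $f>0$ be smooth.*

(i) *If $\int f\,d\sigma=1$, there is a potential with $\omega_\psi^m=f\omega^m$, unique up to a constant.*

(ii) *If $c>0$, there is a unique potential with $\omega_\psi^m=e^{c\psi}f\omega^m$.*

By the implicit function theorem, the solutions depend smoothly on any smooth parameters in $f$. In case (i) we normalize them by $\int\psi\,d\sigma=0$.

We also use Lelong's monotonicity formula for closed positive forms. Applied in finitely many charts and combined with (2.2), it gives a constant $C=C(X,g)$ such that
$$
\int_{B(x,r)}\operatorname{tr}_\omega\omega_\psi\,\mathrm{dvol}_g\leq Cr^{2m-2} \tag{2.3}
$$
for all $x\in X$, all $r>0$ and all potentials $\psi$.

### 2.2 Consequences of a Lower Ricci Bound

Besides the Bishop–Gromov inequality, we need two facts. Neither requires a lower bound on the volume.

**Theorem 2.2.** *Suppose that $\operatorname{Ric}\geq-2g$ and $\operatorname{diam}(X,g)\leq D$.*

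(i) *(Green's function bound [2, Theorem 3.2].) Every smooth $w$ with $\Delta w\geq-m$ satisfies*
$$
\sup w\leq\int w\,d\sigma+C(m,D).
$$

(ii) *(Segment inequality [5, Theorem 2.11].) Let $\zeta\geq0$ be continuous. Let $\mathcal F_\zeta(x,y)$ be the infimum of $\int_\gamma\zeta\,ds$ over minimizing geodesics $\gamma$ from $x$ to $y$. Then*
$$
\iint\mathcal F_\zeta\,d\sigma\,d\sigma\leq C(m,D)\int\zeta\,d\sigma .
$$

## 3. Integral Inequality via Holomorphic Coordinates

In this section the metric is fixed. Constants $C$ and $O(\cdot)$ terms may depend on $(X,g)$, but not on the point $x$ or the time $t$. All of them disappear in a final limit. We always assume $0<t\leq t_0$, where $t_0=t_0(X,g)$ is small.

### 3.1 Bochner's Formula and the Heat Kernel

Let $P_t=e^{t\Delta}$, with kernel $H(x,y,t)$ relative to $\mathrm{dvol}_g$. For fixed $(x,t)$, put
$$
d\mu=H(x,\cdot,t)\,\mathrm{dvol}_g,\qquad r_t^2=4(m+2)\,t\log(1/t),\qquad B_t=B(x,r_t).
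$$
For $y\in B_t$, let $\Pi$ denote parallel transport along the minimizing geodesic between $x$ and $y$, in either direction.

Since $g$ is Kähler, the Hodge Laplacian preserves types and commutes with $\partial$. Let $K(x,y,t)$ be the kernel of the corresponding semigroup on $(1,0)$-forms, so that
$$
\partial P_tf(x)=\int_XK(x,y,t)\,\partial f(y)\,\mathrm{dvol}_g(y). \tag{3.1}
$$
Write $d=d(x,y)$. We use the Gaussian upper bound [15] and Kato's domination inequality [12]:
$$
H\leq Ct^{-m}e^{-d^2/4t},\qquad |K|\leq CH. \tag{3.2}
$$
In particular, $H\leq Ct^2$ outside $B_t$.

Near the diagonal there are asymptotic expansions [4, Chapter 2]
$$
H\sim(2\pi t)^{-m}e^{-d^2/2t}\sum_{l\geq0}t^lb_l,\qquad K\sim(2\pi t)^{-m}e^{-d^2/2t}\sum_{l\geq0}t^la_l. \tag{3.3}
$$
The coefficients are smooth, with $b_0(x,x)=1$ and $a_0=b_0\Pi$. The remainders are uniformly $O(t^N)$, for any given $N$, once enough terms are kept.

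Fix a unitary basis $v_1,\dots,v_m$ of $T^{1,0}_xX$ consisting of eigenvectors of the Ricci tensor, with eigenvalues $\rho_1,\dots,\rho_m$.

**Lemma 3.1.** *There are $(1,0)$-vector fields $\xi_1,\dots,\xi_m$ on $X$, depending on $(x,t)$, such that*
$$
v_j(P_tf)=\int_X\xi_j(f)\,d\mu \tag{3.4}
$$
*for every smooth complex function $f$. They satisfy $|\xi_j|\leq C$ on $X$, and*
$$
\xi_j=\big(1-\tfrac t2\rho_j\big)\Pi v_j+O(tr_t)\quad\text{on }B_t. \tag{3.5}
$$

*Proof.* Define $\xi_j(y)$ by requiring $\eta(\xi_j)=H^{-1}(K\eta)(v_j)$ for all $(1,0)$-covectors $\eta$ at $y$. Then (3.4) follows from (3.1), and the uniform bound follows from (3.2).

On $B_t$ we have $e^{-d^2/2t}\geq t^{2m+4}$. So if we keep enough terms in (3.3), the remainders are $O(t^2H)$ there. Dividing the two expansions gives
$$
H^{-1}K=(1+t\beta_x)\Pi+O(tr_t)\quad\text{on }B_t,\qquad \beta_x=a_1(x,x)-b_1(x,x). \tag{3.6}
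$$

We identify $\beta_x$ by testing (3.1) on holomorphic coordinates. Let $z$ be a smooth function on $X$ that is holomorphic near $x$, and let $\eta=\partial z$. Since $z$ is harmonic near $x$, the left-hand side of (3.1) is $\eta(x)+O(t^2)$. Bochner's formula gives $\operatorname{tr}\nabla^2\eta=\operatorname{Ric}(\eta)$ near $x$.

Now apply the scalar heat semigroup to the components of $\eta$ in a radially parallel frame at $x$. This gives
$$
\int_{B_t}\Pi\eta\,d\mu=\eta(x)+\tfrac t2\operatorname{tr}\nabla^2\eta(x)+O(t^2)=\eta(x)+\tfrac t2\operatorname{Ric}(\eta)(x)+O(t^2).
$$
The complement of $B_t$ contributes $O(t^2)$ to (3.1). By (3.6), the right-hand side of (3.1) is therefore
$$
\eta(x)+t\big(\tfrac12\operatorname{Ric}+\beta_x\big)\eta(x)+o(t).
$$
Since $\eta(x)$ is arbitrary, $\beta_x=-\frac12\operatorname{Ric}$. This proves (3.5). $\square$

### 3.2 Concentrating the Volume at a Point

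By Theorem 2.1(i), for each $(x,t)$ there is a normalized potential $\psi=\psi_{x,t}$ such that $\omega':=\omega_\psi$ satisfies
$$
(\omega')^m=VH(x,\cdot,t)\,\omega^m. \tag{3.7}
$$
In other words, $\mu_\psi=\mu$. Primes will denote norms and Laplacians with respect to $\omega'$. Put $h=\operatorname{tr}_\omega\omega'$, and define
$$
u(x,t)=\int_X\psi\,d\mu-E(\psi).
$$
This is a smooth function on $X\times(0,t_0]$.

**Lemma 3.2.** *We have*
$$
\partial_tu=\int_Xh\,d\mu-m,\qquad \Delta_xu\geq\int_X\Big(h-\sum_j|\xi_j|'^2\Big)d\mu-m. \tag{3.8}
$$

*Proof.* The first variation of $E$ is integration against $\mu$. So when we differentiate $u$ with respect to any parameter, the terms containing the derivative of $\psi$ cancel, and only $H$ is differentiated. Since $\partial_tH=\Delta_xH=\Delta_yH$,
$$
\partial_tu=\int\psi\,\Delta_yH\,\mathrm{dvol}_g=\int\Delta\psi\,d\mu=\int(h-m)\,d\mu .
$$

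Next, take holomorphic coordinates for the variable $x$ whose coordinate vectors at the given point are $v_1,\dots,v_m$. Write $\partial_j$ and $\partial_{\bar j}$ for the derivatives in these parameters, and set $f_j=\partial_{\bar j}\psi$, a complex function of $y$. We have $\partial_{\bar j}u=\int\psi\,\partial_{\bar j}H\,\mathrm{dvol}_g$. Differentiating again and summing,
$$
\Delta_xu=\int(h-m)\,d\mu+\sum_j\int\bar f_j\,\partial_{\bar j}H\,\mathrm{dvol}_g. \tag{3.9}
$$

Differentiating the logarithm of (3.7) gives $\Delta'f_j=H^{-1}\partial_{\bar j}H$. Since $\mu$ is the normalized volume measure of $\omega'$,
$$
\int\bar f_j\,\partial_{\bar j}H\,\mathrm{dvol}_g=\int\bar f_j\,\Delta'f_j\,d\mu=-\int|\partial f_j|'^2\,d\mu. \tag{3.10}
$$
Take complex conjugates, and apply (3.4) to the fixed function $f_j$:
$$
-\int|\partial f_j|'^2\,d\mu=\int f_j\,\partial_jH\,\mathrm{dvol}_g=\int\xi_j(f_j)\,d\mu .
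$$
By the Cauchy–Schwarz inequality for $\omega'$, it follows that $\int|\partial f_j|'^2d\mu\leq\int|\xi_j|'^2d\mu$. Inserting this into (3.9) and (3.10) proves the lemma. $\square$

We can now define the weight. Let $A=A(x,t)$ be the positive Hermitian form on $T^{1,0}_xX$ given by
$$
A(v,\bar v)=t\int_{B_t}|\Pi v|'^2\,d\mu .
$$
Its trace and determinant are taken with respect to $\omega$. We write $\langle\operatorname{Ric},A\rangle=\sum_j\rho_jA(v_j,\bar v_j)$.

**Lemma 3.3.** *If $t_0$ is small enough, then for all $x\in X$ and $0<t\leq t_0$:*

(i) $\Delta_xu\geq\langle\operatorname{Ric},A\rangle-m-Cr_t$,

(ii) $\det A\geq(2\pi e)^{-m}V$,

(iii) $\operatorname{tr}A\leq t\,\partial_tu+mt$.

*Proof.* (i) Sum (2.3) over the dyadic annuli of radii $2^l\sqrt t$, using the Gaussian bound in (3.2). This gives
$$
t\int_Xh\,d\mu\leq C. \tag{3.11}
$$
For every tangent vector $v$ we have $|v|'^2\leq h|v|^2$. Outside $B_t$ we have $H\leq Ct^2$ and $|\xi_j|\leq C$. By (2.2), this region therefore contributes $O(t^2)$ to the last integral in (3.8).

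On $B_t$, the vectors $\Pi v_j$ form a unitary basis for $\omega$, so $h=\sum_j|\Pi v_j|'^2$. Hence (3.5) gives
$$
h-\sum_j|\xi_j|'^2=t\sum_j\rho_j|\Pi v_j|'^2+O(tr_t)\,h .
$$
Integrate against $\mu$. By (3.11), the error term contributes $O(r_t)$, and (i) follows from (3.8).

(ii) By (3.7), the Hermitian form $v\mapsto|\Pi v|'^2$ has determinant $VH$. The function $\det^{1/m}$ is concave and homogeneous of degree one on positive Hermitian forms. Therefore
$$
(\det A)^{1/m}\geq tV^{1/m}\int_{B_t}H^{1+1/m}\,\mathrm{dvol}_g .
$$
By (3.3), and because $r_t/\sqrt t\to\infty$, the right-hand side converges as $t\to0$ to
$$
V^{1/m}(2\pi)^{-1}(1+1/m)^{-m},
$$
uniformly in $x$. Since $(1+1/m)^m<e$, this proves (ii).

(iii) We have $\operatorname{tr}A\leq t\int_Xh\,d\mu$. Now use the first identity in (3.8). $\square$

The bound (3.11) for the trace of $A$ depends on the metric in an uncontrolled way. The next lemma replaces it, on average over $t$, by a bound in terms of $\alpha$.

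**Lemma 3.4.** *For $0<a<\alpha$ there is $C=C(X,g,a)$ such that*
$$
u(x,t)\geq-\frac ma\log\frac1t-C .
$$

*Proof.* Put $\tilde\psi=\psi-\sup\psi$. Since $E(\psi)\leq\sup\psi$, we have $u\geq\int\tilde\psi\,d\mu$. By Jensen's inequality for the probability measure $\mu$,
$$
-a\int\tilde\psi\,d\mu\leq\log\int e^{-a\tilde\psi}\,\mathrm{dvol}_g+\int\log H\,d\mu .
$$
The first term on the right is bounded because $a<\alpha$. The second is at most $m\log(1/t)+C$ by (3.2). $\square$

### 3.3 Obtaining the Total Scalar Curvature

Integrating Lemma 3.3(i) over the closed manifold $X$ gives the weighted inequality on which everything else rests.

**Proposition 3.5.** *For $0<t\leq t_0$,*
$$
\int_X\langle\operatorname{Ric},A(\cdot,t)\rangle\,\mathrm{dvol}_g\leq(m+Cr_t)\,V. \tag{3.12}
$$

It remains to remove the weight.

**Theorem 3.6.** *Let $\kappa\geq0$ be such that $2\pi c_1(X)+\kappa[\omega]$ is nef. Then*
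$$
\int_X(R_g+2m\kappa)\,\mathrm{dvol}_g\leq2(2\pi em)^m\,\alpha^{1-m}\Big(1+\frac\kappa\alpha\Big). \tag{3.13}
$$

*Proof.* We first reduce to a pointwise Ricci bound. By (2.1), both sides of (3.13) depend only on $[\omega]$ and $\kappa$, and they are continuous in $\kappa$. For $\kappa'>\kappa$, the class $2\pi c_1(X)+\kappa'[\omega]$ contains a Kähler form $\theta$. Write
$$
\operatorname{Ric}(\omega)+\kappa'\omega-\theta=i\partial\bar\partial f,
$$
and use Theorem 2.1(ii) to solve $\omega_\psi^m=e^{\kappa'\psi+f}\omega^m$. Then
$$
\operatorname{Ric}(\omega_\psi)=\theta-\kappa'\omega_\psi\geq-\kappa'\omega_\psi .
$$
Hence it suffices to prove (3.13) when $\operatorname{Ric}\geq-\kappa g$.

Let $\lambda(x,t)$ be the smallest eigenvalue of $A$. Since $\rho_j+\kappa\geq0$ for every $j$,
$$
\tfrac12\lambda\,(R_g+2m\kappa)\leq\langle\operatorname{Ric},A\rangle+\kappa\operatorname{tr}A. \tag{3.14}
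$$
By Lemma 3.3(ii),
$$
\lambda\geq\frac{\det A}{(\operatorname{tr}A)^{m-1}}\geq(2\pi e)^{-m}V(\operatorname{tr}A)^{1-m}. \tag{3.15}
$$

Fix $0<a<\alpha$. For $L\geq1$, denote the logarithmic average of a function $f(t)$ by
$$
[f]_L=\frac1L\int_{t_0e^{-L}}^{t_0}f(t)\,\frac{dt}t .
$$
Lemma 3.3(iii) and Lemma 3.4 give, uniformly in $x$,
$$
[\operatorname{tr}A]_L\leq\frac{u(x,t_0)-u(x,t_0e^{-L})+mt_0}{L}\leq\frac ma+\frac CL .
$$
The function $\tau\mapsto\tau^{1-m}$ is convex and nonincreasing. So (3.15) and Jensen's inequality give, again at every point,
$$
[\lambda]_L\geq(2\pi e)^{-m}V\Big(\frac ma+\frac CL\Big)^{1-m}.
$$

Now average (3.14) in $t$, integrate over $X$, and apply (3.12). We have $R_g+2m\kappa\geq0$ and $[r_t]_L\leq C/L$. Letting $L\to\infty$, we obtain
$$
\tfrac12(2\pi e)^{-m}V\Big(\frac am\Big)^{m-1}\int_X(R_g+2m\kappa)\,\mathrm{dvol}_g\leq mV\Big(1+\frac\kappa a\Big).
$$
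Cancel $V$ and let $a\to\alpha$. $\square$

**Remark 3.7.** Closedness is used essentially in Proposition 3.5, where $\int_X\Delta_xu=0$. Testing against a cutoff function would instead leave a term involving the oscillation of $u$. Our estimates bound this oscillation only by a multiple of $\log(1/t)$, which is why the argument does not give the estimate on a single ball of a complete manifold.

## 4. Total Scalar Curvature under a Lower Ricci Bound

Throughout this section, $\operatorname{Ric}\geq-g$ and $\operatorname{diam}(X,g)\leq D$. **All constants now depend only on $m$ and $D$.**

To bound $\alpha$, we deform $\omega$ within its class while keeping a lower Ricci bound. The following lemma controls the diameter along the deformation.

**Lemma 4.1.** *There is $\eta=\eta(m,D)>0$ with the following property. Let $\omega'\in[\omega]$ be a Kähler form, and write $(\omega')^m=e^F\omega^m$. If*
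$$
\operatorname{Ric}(\omega')\geq-2\omega',\qquad\int|e^F-1|\,d\sigma\leq\eta,
$$
*then $\operatorname{diam}(X,\omega')\leq2D+6$.*

*Proof.* Let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $\omega'$ with respect to $\omega$, and set
$$
\zeta=\Big(\sum_j\big(\sqrt{\lambda_j}-1\big)^2\Big)^{1/2}.
$$
By the inequality of arithmetic and geometric means,
$$
\sum_j\sqrt{\lambda_j}\geq me^{F/2m}\geq m\min(1,e^F)\geq m-m|e^F-1| .
$$
Together with (2.2), this gives $\int\zeta^2d\sigma\leq2m\eta$.

For every tangent vector we have $|v|'\leq(1+\zeta)|v|$. So the distance function of $\omega'$ satisfies
$$
d'(x,y)\leq D+\mathcal F_\zeta(x,y).
$$
By Theorem 2.2(ii), there is a point $x_0$ with $\int\mathcal F_\zeta(x_0,\cdot)\,d\sigma\leq C\sqrt\eta$. Hence the set $G=\{d'(x_0,\cdot)\leq D+1\}$ satisfies $\sigma(X\setminus G)\leq C\sqrt\eta$. For the normalized volume measure $\sigma'=e^F\sigma$ of $\omega'$, it follows that
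$$
\sigma'(X\setminus G)\leq C\sqrt\eta+\eta. \tag{4.1}
$$
We take $\eta$ small enough that $\sigma'(G)\geq\frac12$.

Suppose that some point $y$ has $d'(x_0,y)=D+3$. Then the $\omega'$-ball $B'(y,1)$ is disjoint from $G$, while $B'(y,2D+5)$ contains $G$. The Bishop–Gromov inequality for $\omega'$ gives $\sigma'(B'(y,1))\geq c(m,D)>0$. For small $\eta$ this contradicts (4.1). Since $X$ is connected, every point lies within $d'$-distance $D+3$ of $x_0$. $\square$

**Theorem 4.2.** *There are $a,C>0$, depending only on $m$ and $D$, such that every potential $\varphi$ with $\sup\varphi=0$ satisfies*
$$
\int_Xe^{-a\varphi}\,d\sigma\leq C .
$$

*Proof.* Let $\eta$ be as in Lemma 4.1. Let $C_1$ be the constant of Theorem 2.2(i) for the diameter bound $2D+6$, and put
$$
a=\min\{1,\eta^2/(4C_1)\}.
$$
For $s\in[0,a]$, use Theorem 2.1(ii) to find a potential $\psi=\psi_s$ such that $\omega_s=\omega_{\psi_s}$ solves
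$$
\omega_s^m=e^{F}\omega^m,\qquad F=F_s=2\psi_s-s\varphi .
$$
The solution depends smoothly on $s$, and $\psi_0=0$. Since $i\partial\bar\partial\varphi\geq-\omega$,
$$
\operatorname{Ric}(\omega_s)=\operatorname{Ric}(\omega)-2(\omega_s-\omega)+s\,i\partial\bar\partial\varphi\geq-2\omega_s+(1-s)\omega\geq-2\omega_s .
$$
Set
$$
\epsilon(s)=\int|e^F-1|\,d\sigma,\qquad S=\int F(e^F-1)\,d\sigma\geq0 .
$$

*Step 1: $\epsilon(s)\leq\eta/2$ for all $s\in[0,a]$.* Suppose that $\epsilon(s)\leq\eta$. By Lemma 4.1, Theorem 2.2(i) then applies to $\omega_s$ with the constant $C_1$.

The function $w=\varphi-\psi$ satisfies $\omega_s+i\partial\bar\partial w=\omega_\varphi>0$, so $\Delta_{\omega_s}w\geq-m$. Therefore
$$
\int w\,d\sigma\leq\sup w\leq\int w\,e^Fd\sigma+C_1 .
$$
Writing $F=(2-s)\psi-sw$, we find
$$
S=-(2-s)I(\psi)+s\int w\,(1-e^F)\,d\sigma .
$$
Since $I(\psi)\geq0$ and $2-s\geq1$, it follows that
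$$
S+I(\psi)\leq C_1s. \tag{4.2}
$$

We have $0<(e^F-1)/F\leq(e^F+1)/2$, where the quotient is read as $1$ at $F=0$. The right-hand side has $\sigma$-integral one. By the Cauchy–Schwarz inequality,
$$
\epsilon(s)^2\leq S\int\frac{e^F-1}{F}\,d\sigma\leq S\leq C_1s\leq\eta^2/4 .
$$
So the continuous function $\epsilon$ takes no value in $(\eta/2,\eta]$ on $[0,a]$. Since $\epsilon(0)=0$, the claim follows. In particular, (4.2) and the diameter bound hold at $s=a$.

*Step 2: a lower bound for $\psi=\psi_a$.* Jensen's inequality gives $\int Fe^Fd\sigma\geq0$, and so
$$
\int F\,d\sigma\geq-S\geq-C_1 .
$$
Theorem 2.2(i) for $\omega$ gives $\int\varphi\,d\sigma\geq-C_1$. Since $2\psi=F+a\varphi$ and $a\leq1$, we obtain $\int\psi\,d\sigma\geq-C_1$.

Finally, $\Delta_{\omega_a}(-\psi)=\operatorname{tr}_{\omega_a}\omega-m\geq-m$. Applying Theorem 2.2(i) for $\omega_a$ and then (4.2),
$$
\sup(-\psi)\leq C_1-\int\psi\,e^Fd\sigma=C_1+I(\psi)-\int\psi\,d\sigma\leq3C_1 .
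$$
We conclude that
$$
\int e^{-a\varphi}\,d\sigma=\int e^{-2\psi}e^F\,d\sigma\leq e^{6C_1}. \qquad\square
$$

We can now prove the main result.

**Theorem 4.3.** *If $\operatorname{Ric}\geq-g$ and $\operatorname{diam}(X,g)\leq D$, then*
$$
\int_XR_g\,\mathrm{dvol}_g\leq C(m,D),\qquad\int_X|\operatorname{Ric}|\,\mathrm{dvol}_g\leq C(m,D).
$$
*If $\operatorname{Ric}\geq0$, then $\int_XR_g\,\mathrm{dvol}_g\leq C(m)\operatorname{diam}(X,g)^{2m-2}$.*

*Proof.* The class $2\pi c_1(X)+[\omega]$ contains the semipositive form $\operatorname{Ric}(\omega)+\omega$, so it is nef. By Theorem 4.2, $\alpha\geq a(m,D)$. Theorem 3.6 with $\kappa=1$ now gives
$$
\int_X(R_g+2m)\,\mathrm{dvol}_g\leq C(m,D),
$$
which implies the first estimate.

The tensor $\operatorname{Ric}+g$ is nonnegative with trace $R_g+2m$. Hence $|\operatorname{Ric}|\leq(R_g+2m)+2m$. The second estimate follows, because $V\leq C(m,D)$ by Bishop's inequality.

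If $\operatorname{Ric}\geq0$, rescale the metric to have diameter one and apply the first estimate. $\square$

By (2.1), the bound on the total scalar curvature passes to every Kähler metric in the class $[\omega]$. The theorem also gives the rate of collapse mentioned in the introduction: if the average scalar curvature is at least $\Lambda>0$, then $V\leq C(m,D)/\Lambda$.

## 5. Examples

### 5.1 Riemann surfaces

For $m=1$, equation (3.7) reads $\omega'=VH\omega$. Thus
$$
A=tV\int_{B_t}H^2\,\mathrm{dvol}_g\longrightarrow\frac{V}{4\pi}\qquad\text{as }t\to0 .
$$
Proposition 3.5 becomes $\int_XR_g\,\mathrm{dvol}_g\leq8\pi$. This is the Gauss–Bonnet bound, and it is attained by the sphere. So the constant in (3.12) is sharp in this dimension.

### 5.2 Collapsing products with nonnegative Ricci curvature

Let $X_\epsilon$ be the product of a round $\mathbb{CP}^1$ of area $\epsilon$ with a fixed flat complex torus $T$ of dimension $m-1$. Then $\operatorname{Ric}\geq0$, the diameter stays bounded as $\epsilon\to0$, and
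$$
\int_{X_\epsilon}R_g\,\mathrm{dvol}_g=8\pi\operatorname{Vol}(T),\qquad\operatorname{Vol}(X_\epsilon)=\epsilon\operatorname{Vol}(T).
$$
So the total scalar curvature need not tend to zero under collapse, and Theorem C has no analogue for the average scalar curvature. The rate $V\leq C/\Lambda$ is attained up to a constant. Rescaling $T$ shows that the diameter bound cannot be dropped when $m\geq2$.

### 5.3 Positive scalar curvature is not enough

For any $\Lambda>0$ there is a metric on the two-torus $\Sigma$ with diameter at most $1$ and area at least $\Lambda$. To obtain one, attach many thin fingers of length $1/4$ to a small flat torus. Like every metric on an oriented surface, it is Kähler.

Take the product of $\Sigma$ with a round $\mathbb{CP}^1$ of small area. If that area is small enough, the resulting Kähler surface has $R_g\geq1$ and diameter at most $2$. By the Gauss–Bonnet theorem on the two factors,
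$$
\int R_g\,\mathrm{dvol}_g=8\pi\operatorname{Area}(\Sigma)\geq8\pi\Lambda .
$$
Hence the lower Ricci bound in Theorem C cannot be replaced by a lower bound on the scalar curvature.
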